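\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Exp}{\mathop{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bGam}{\mathbf{\Gamma}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\re}{\operatorname{Re}}

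\title{Algorithmic Inverse Theorems over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Goldreich-Levin theorem for nilsequences of every degree. Given a nilmanifold $G/\Gamma$, a Lipschitz function $F$ on it, and query access to a bounded function $f$ on $[N]$, our algorithm finds a polynomial sequence $g$ for which the correlation of $F(g(n)\Gamma)$ with $f$ is within $\varepsilon$ of the maximum. It makes $\tilde O(\varepsilon^{-2}\log N)$ queries. Its running time is polynomial in $\log N$ and quasipolynomial in $1/\varepsilon$. As a consequence, we obtain an algorithmic version of the Green-Tao-Ziegler inverse theorem for the Gowers $U^{s+1}[N]$-norm, for every $s$, with the quasipolynomial bounds of Leng, Sah, and Sawhney.
\end{abstract}

\section{Introduction}

Inverse theorems in additive combinatorics deduce algebraic structure from a statistic that is easy to measure. Applications in computer science usually require the structure to be found, and in time polylogarithmic in the size of the ambient group. The model result is the Goldreich-Levin algorithm \cite{GL}, which finds the large Fourier coefficients of a function on $\F_2^n$.

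Over $\F_2^n$, the quadratic case is now well understood. After the work of Tulsiani and Wolf \cite{TW}, Bri\"et and Castro-Silva \cite{BC} showed how to find a quadratic phase whose correlation with $f$ is within $\varepsilon$ of the best one, with quasipolynomial dependence on $1/\varepsilon$. Arunachalam, Castro-Silva, Dutt, and Gur \cite{ACDG} used this to prove an algorithmic polynomial Freiman-Ruzsa theorem for constant doubling (see also \cite{CBADG}). Arunachalam, Dutt, Grewal, and Gupte \cite{ADGG} then made the dependence on the doubling constant polynomial. A cubic algorithm over finite fields was given by Kim, Li, and Tidor \cite{KLT}.

Vector spaces over finite fields were introduced into the subject as a model for the integers. The central inverse theorem over the integers is due to Green, Tao, and Ziegler \cite{GTZ}, and its structured objects are \emph{nilsequences}. These include polynomial phases such as $e(\alpha n^3)$ and smoothed bracket phases such as $e(\alpha n\lfloor \beta n\rfloor)$, where $e(t)=e^{2\pi it}$. Definitions are recalled in Section~\ref{sec:prelim}. Throughout, $s\ge1$ is fixed and implied constants may depend on $s$.

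\begin{theorem}[Combinatorial inverse theorem, Leng-Sah-Sawhney \cite{LSS}]\label{thm:LSS}
Let $0<\delta<1/2$, and let $f:[N]\to\C$ be $1$-bounded with $\|f\|_{U^{s+1}[N]}\ge\delta$. Then, for some $Q=\exp(\log^{O(1)}(2/\delta))$, there is a $1$-bounded nilsequence $\chi$ of degree at most $s$, dimension at most $\log Q$, and complexity and Lipschitz norm at most $Q$, such that $|\Exp_{n\in[N]}f(n)\overline{\chi(n)}|\ge1/Q$.
\end{theorem}

\subsection{Algorithmic inverse theorems}

A nilsequence on $[N]$ is described by $O_\delta(\log N)$ bits, so exhaustive search finds $\chi$ in time $N^{O_\delta(1)}$. \emph{Can it be found in time polynomial in $\log N$?} For $s=1$ this is achieved by the sparse Fourier algorithms of \cite{GGIMS,AGS}. For $s=2$, Candela, Gonz\'alez-S\'anchez, and Szegedy \cite{CGS} give spectral algorithms that operate on $N\times N$ matrices. We are not aware of a published sublinear-time algorithm for any $s\ge2$.

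Our main result answers the question in every degree. Like the algorithm of \cite{BC}, it finds a nearly \emph{best} correlator, and it does so within any prescribed family of nilsequences.

\begin{theorem}[Goldreich-Levin for nilsequences]\label{thm:main}
Let $G/\Gamma$ be a nilmanifold of degree at most $s$, dimension $d\ge1$ and complexity at most $M$, where $M\ge2$. Let $F:G/\Gamma\to\C$ be $1$-bounded with $\|F\|_\Lip\le M$. Let $0<\varepsilon<1/2$ and $\Lambda=d\log(M/\varepsilon)$. There is a randomized algorithm that, given $G/\Gamma$ and query access to $F$ and to a $1$-bounded $f:[N]\to\C$, returns with probability at least $0.9$ a polynomial sequence $g$ in $G$ such that
\[
\re\Exp_{n\in[N]}f(n)\overline{F(g(n)\Gamma)}\ \ge\ \sup_{g'}\ \re\Exp_{n\in[N]}f(n)\overline{F(g'(n)\Gamma)}-\varepsilon .
\]
The supremum is over all polynomial sequences $g'$ in $G$. The algorithm runs in time $\exp(\Lambda^{O(1)})(\log N)^{O(1)}$ and makes $\varepsilon^{-2}\Lambda^{O(1)}\log N\log\log N$ nonadaptive queries to $f$.
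\end{theorem}

The sequence $g$ is returned as a list of rational coefficients. No equidistribution or periodicity is assumed of the competitors $g'$.

\begin{theorem}[Algorithmic inverse theorem]\label{thm:inverse}
Given $\delta$ and query access to a function $f$ as in Theorem~\ref{thm:LSS}, a randomized algorithm running in time $\exp(\log^{O(1)}(2/\delta))(\log N)^{O(1)}$ returns, with probability at least $2/3$, an explicit nilsequence $\chi$ satisfying the conclusion of that theorem.
\end{theorem}

\paragraph{Optimality.} Both tasks require $\Omega(\log N)$ queries, even for Boolean functions (Section~\ref{sec:lower}). The dependence of the query complexity on $N$ is thus optimal up to a factor of $\log\log N$.

\subsection{Structure-vs-randomness decomposition}

Iterating Theorem~\ref{thm:inverse} gives an algorithmic decomposition in the style of Gowers and Wolf \cite{GW}. Its quadratic analogue over $\F_2^n$ is due to \cite{TW}.

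\begin{theorem}[Algorithmic decomposition]\label{thm:decomp}
Let $0<\varepsilon<1/2$. There is $Q=\exp(\log^{O(1)}(2/\varepsilon))$ and a randomized algorithm running in time $Q(\log N)^{O(1)}$ with the following guarantee. Given query access to a $1$-bounded $f:[N]\to\C$, with probability at least $2/3$ it returns at most $Q$ coefficients $|c_j|\le1$ and nilsequences $\chi_j$ such that
\[
f=\sum_jc_j\chi_j+f_1+f_2,\qquad \|f_1\|_{U^{s+1}[N]}\le\varepsilon,\qquad \Exp|f_2|\le\varepsilon .
\]
Each $\chi_j$ has degree at most $s$, dimension at most $\log Q$, and complexity and Lipschitz norm at most~$Q$.
\end{theorem}

\subsection{Technical overview}

\paragraph{A greedy search through the scales.} As in sparse Fourier algorithms, we embed $[N]$ in $\Z_p$ and read $f$ along a random progression $m\mapsto x+qm$. By a construction of Manners \cite{Man}, the optimal nilsequence is still a nilsequence in the variable $m$. By pairwise independence, its correlation is already visible on a range $m<L_0$ whose length does not depend on $N$. We solve the problem on such a range by exhaustive search. We then enlarge the range geometrically, each time making the best small correction to the current sequence.

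\paragraph{The obstacle.} Algorithms of Goldreich-Levin type usually keep a short list of candidates. Here the number of good candidates at scale $L$ can be a power of $L$, since some parameters of a nilsequence may have little effect on its correlation. We therefore keep just one candidate. Each step may then lose a little correlation, and there are about $\log N$ steps. The main task is to show that these losses do not add up.

\paragraph{Proof outline.} For the analysis only, we replace $f$ by a combination of periodic nilsequences with underlying polynomial sequences $w_j$. The correlation of a candidate $z$ is then determined by the algebraic relations of small height that hold between $z$ and the $w_j$. We deduce this from Leng's equidistribution theorem \cite{Leng}, applied to one $w_j$ at a time in order to keep the dimension polylogarithmic.

After the random dilation, every approximate relation among the $w_j$ is exact. A Helly-type argument then shows that all the approximate relations of $z$ can be made exact simultaneously. Their solutions contain a coset of a connected subgroup $\bK$, and generic points of this coset keep the correlation of $z$ at \emph{every} later scale. Finally, as the scale grows, relations can be lost but not gained, so $\bK$ can only grow. This happens $O(d)$ times, and we charge all the losses to these events.

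\paragraph{Future directions.} Our running time is quasipolynomial, not polynomial, in $1/\varepsilon$. We do not know whether polynomial time is possible, even for the Heisenberg nilmanifold. It would also be interesting to treat all finite abelian groups by a single algorithm.

\section{Preliminaries}\label{sec:prelim}

We write $Q^+$ for a quantity of the form $\exp(\log^{O(1)}Q)$, which may change from line to line. We write $Q\prec Q'$ if $Q'\ge\exp(\log^CQ)$ for a sufficiently large constant $C$. In that case $Q'$ exceeds any needed fixed power of the finitely many quantities $Q^+$ in the argument. Averages $\Exp_{m<L}$ are over $0\le m<L$. For $\Omega=[N]$ or $\Z_p$, the quantity $\|f\|_{U^k(\Omega)}^{2^k}$ is the average of the usual alternately conjugated product of values of $f$ over all $k$-dimensional cubes in $\Omega$.

\subsection{Nilmanifolds}

We follow \cite{GT,LSS}. A \emph{nilmanifold of degree at most $k$} is a quotient $E/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice, together with connected rational subgroups $E=E_0=E_1\supseteq\dots\supseteq E_{k+1}=\{1\}$ such that $[E_i,E_j]\subseteq E_{i+j}$. We write $\mathfrak e_i$ for their Lie algebras and $E_{(i)}$ for the lower central series. The \emph{complexity} is at most $Q$ if $E/\Gamma$ is equipped with an adapted Mal'cev basis whose structure constants have height at most $Q$. We say that the \emph{size} is at most $Q$ if in addition $\dim E\le\log Q$. All degrees in this paper are $O(1)$.

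A \emph{polynomial sequence} is a map $g(t)=\exp(\sum_{e\ge0}t^eX_e)$ with $X_e\in\mathfrak e_e$. In two variables, the coefficient of a monomial of total degree $e$ must lie in $\mathfrak e_e$. These maps form a group under pointwise multiplication. A \emph{nilsequence} is a function $F(g(n)\Gamma)$ with $F$ Lipschitz; the norm $\|F\|_\Lip$ includes $\|F\|_\infty$. We call $g$ \emph{$p$-periodic} if $g(n+p)\Gamma=g(n)\Gamma$ for all $n\in\Z$.

For $g\in E$, let $\|g\|$ be the largest absolute value of a coordinate of $\log g$. We call $g$ \emph{$Q$-rational} if these coordinates have a common denominator at most $Q$. A subgroup is \emph{$Q$-rational} if it is connected and its Lie algebra has a basis of integer vectors with entries at most $Q$ in absolute value.

We use the following standard facts about nilmanifolds of size at most $Q$. See \cite[Appendix A]{GT}, and the appendices of \cite{Leng,LSS} for the dependence on the dimension. The facts are unaffected by a rational change of basis of height $Q^+$.

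\begin{enumerate}[(F1)]
\item In exponential coordinates, multiplication is a polynomial map of degree $O(1)$ whose coefficients have magnitude and common denominator at most $Q^+$. For some integer $r\le Q^+$ we have $\exp(r\Z^{\dim E})\subseteq\Gamma\subseteq\exp(r^{-1}\Z^{\dim E})$. If $\|g\|\le Q$, then left translation by $g$ is $Q^+$-Lipschitz on $E/\Gamma$ and moves every point by at most $Q^+\|g\|$.
\item Every element of a $Q$-rational subgroup $H$ equals $h\gamma$ with $\|h\|\le Q^+$ and $\gamma\in H\cap\Gamma$. Sums and intersections of $\log^{O(1)}Q$ subspaces that are $Q$-rational are $Q^+$-rational. Linear maps of height $Q$ have right inverses of height $Q^+$ on their images.
\item Let $H'\lhd H$ be $Q$-rational subgroups, and let $b$ be $Q$-rational with $\|b\|\le Q$. Then $H/H'(H\cap b\Gamma b^{-1})$, with the induced filtration, has size $Q^+$, in a basis of height $Q^+$ with respect to the original one. If $\|F\|_\Lip\le Q$ and $y\mapsto F(yb\Gamma)$ descends to this nilmanifold, then it has Lipschitz norm $Q^+$ there.
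\item Suppose $E_{(c+1)}=\{1\}$. We say that $\Phi$ has \emph{frequency} $\xi:E_{(c)}\to\R$ if $\Phi(ay)=e(\xi(a))\Phi(y)$ for $a\in E_{(c)}$. Every function of Lipschitz norm at most $Q$ is uniformly within $1/Q$ of a sum of $Q^+$ functions that have Lipschitz norm $Q^+$ and a frequency of height $Q^+$.
\end{enumerate}

\subsection{Groups of polynomial sequences}

We write $\bE$ for the group of polynomial sequences $z$ in $E$ with $z(0)=1$, and $\bGam$ for the lattice of those with $z(\Z)\subseteq\Gamma$. We take the coefficients $X_e$ as coordinates. Facts (F1) and (F2) hold for $\bE$, and for the groups of all polynomial sequences in one or two variables.

The dilation $(D_Lz)(t)=z(t/L)$ is an automorphism of $\bE$. A subgroup is \emph{graded} if it is invariant under all dilations. Put
\[
\|z\|_L=\|D_L^{-1}z\|=\max_{e\ge1}L^e\|X_e\|_\infty .
\]
Then $\|u^{-1}\|_L=\|u\|_L$, and $\|u\|_L\le(L/L')\|u\|_{L'}$ for $L\le L'$. If $\|u\|_L$, $\|v\|_L$ and $\|\Phi\|_\Lip$ are at most $Q$, then (F1) gives, for $0\le m\le L$,
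\begin{equation}\label{eq:small}
\|uv\|_L,\ \|vu\|_L\le\|v\|_L+Q^+\|u\|_L,\qquad |\Phi(u(m)z(m)\Gamma)-\Phi(z(m)\Gamma)|\le Q^+\|u\|_L .
\end{equation}

\begin{definition}[Flats]
A \emph{$Q$-flat} is a set $Z=\bH\gamma\bGam\subseteq\bE$, where $\gamma$ is $Q$-rational and $\bH$ is a graded $Q$-rational subgroup, called the \emph{group} of $Z$. A sequence $z$ is \emph{$Q$-near $Z$ at scale $L$} if $z\in uZ$ for some $u$ with $\|u\|_L\le Q$.
\end{definition}

By (F1) and (F2), there are at most $Q^+$ different $Q$-flats.

\subsection{Higher-order Fourier analysis}

A \emph{horizontal character} is a continuous homomorphism $\theta:E\to\R$ with $\theta(\Gamma)\subseteq\Z$. For $P(n)=\sum_e\alpha_e\binom ne$, put $\|P\|_{C^\infty[L]}=\max_{e\ge1}L^e\|\alpha_e\|_{\R/\Z}$.

\begin{theorem}[Leng \cite{Leng}; see also {\cite[Section 5]{LSS}}]\label{thm:leng}
Let $E/\Gamma$ have size at most $Q$, with $E_{(c+1)}=\{1\}$. Let $\Phi$ have Lipschitz norm at most $Q$ and a frequency $\xi$ of height at most $Q$. Suppose $L\succ Q$ and $|\Exp_{n\in[L]}\Phi(g(n)\Gamma)|\ge1/Q$ for a polynomial sequence $g$. Then there are at most $\dim E$ horizontal characters $\theta_i$ of height $Q^+$ such that $\|\theta_i\circ g\|_{C^\infty[L]}\le Q^+$, and $\xi$ vanishes on every $c$-fold commutator of elements of $\bigcap_i\ker\theta_i$.
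\end{theorem}

\begin{lemma}[Converse to the inverse theorem, {\cite[Appendix B]{LSS}}]\label{lem:converse}
Suppose a $1$-bounded $f:[L]\to\C$ has correlation at least $1/Q$ with a nilsequence of degree at most $s$ whose size and Lipschitz norm are at most $Q$. Then $\|f\|_{U^{s+1}[L]}\ge1/Q^+$.
\end{lemma}

We also use two classical inequalities. The \emph{generalized von Neumann inequality} states that $|\Exp_{x,q\in\Z_p}\prod_{i=0}^kf_i(x+a_iq)|\le\min_i\|f_i\|_{U^k(\Z_p)}$ for $p$ prime, distinct $a_i\in\Z_p$ and $1$-bounded $f_i$. The \emph{maximal ergodic inequality} states that $\Pr[\sup_n\Exp_{i<n}\psi\circ T^i>\lambda]\le\Exp\psi/\lambda$ for $\psi\ge0$ and measure-preserving $T$.

\section{Algorithmic lemmas}\label{sec:lemmas}

\subsection{Reading a function along a random progression}\label{sec:lift}

We first recall, in a form suited to our needs, the construction of Manners \cite{Man}. Let $G/\Gamma$ have size at most $Q$. Let $\poly_e$ be the group of maps $h(k)=\exp(\sum_{i\ge0}k^iX_i)$ with $X_i\in\mathfrak g_{i+e}$. The \emph{lift} of $G$ is the set $\tilde G=\poly_1\times\R$ with the product
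\[
(h,\tau)(h',\tau')=\big(h(\cdot+\tau')\,h',\ \tau+\tau'\big).
\]
It carries the lattice $\tilde\Gamma=\{(h,\tau):h(\Z)\subseteq\Gamma,\ \tau\in\Z\}$ and the filtration $\tilde G_e=\poly_e\times\{0\}$ for $e\ge2$. This is a filtration because differentiation maps the Lie algebra of $\poly_e$ into that of $\poly_{e+1}$. The lift has dimension $O(\dim G+1)$ and size $Q^+$, and it obeys the same degree bound as $G$.

Let $\|F\|_\Lip\le Q$, and let $\varphi:\R\to[0,1]$ be $O(1)$-Lipschitz and supported in a subinterval of $[-2,2]$ of length less than $1$. For $A\in\poly_0$ and $\beta\in[0,1]$, define
\[
\Phi_{A,\beta}(h,\tau)=\sum_{k\in\Z}\varphi(\beta+\tau+k)\,F\big(A(k+\tau)h(k)\Gamma\big).
\]
This function is right $\tilde\Gamma$-invariant, and it is $1$-bounded if $F$ is. Only terms with $k+\tau=O(1)$ contribute, so its Lipschitz norm is $Q^+$ when $\|A\|\le Q^+$.

Fix $\alpha\in\R$. The formula
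\begin{equation}\label{eq:PZ}
z(m)=\big(A(\cdot+\alpha m)^{-1}P(m,\cdot),\ \alpha m\big)
\end{equation}
gives a bijection between two kinds of objects: two-variable polynomial sequences $P$ in $G$ with $P(0,\cdot)=A$, and polynomial sequences $z$ in $\tilde G$ with $z(0)=1$ and second coordinate $\alpha m$. Under this bijection,
\begin{equation}\label{eq:lift}
\Phi_{A,\beta}(z(m)\tilde\Gamma)=\sum_{k\in\Z}\varphi(\beta+\alpha m+k)\,F(P(m,k)\Gamma).
\end{equation}

\begin{lemma}[Periodic inverse theorem]\label{lem:periodic}
Let $k\ge2$ be $O(1)$, and let $u:\Z_p\to\C$ be $1$-bounded with $\|u\|_{U^k(\Z_p)}\ge1/Q$. Then $u$ has correlation $1/Q^+$ with a $1$-bounded nilsequence of degree less than $k$, of size and Lipschitz norm $Q^+$, whose polynomial sequence is $p$-periodic.
\end{lemma}

\begin{proof}
By a partition of unity on $\R/\Z$ and the triangle inequality, there is a cutoff $\varphi$, supported on an interval of length at most $1/4$, such that $u(n)\varphi(n/p)$ has $U^k$-norm $\Omega(1/Q)$ on the corresponding interval of integers. Theorem~\ref{thm:LSS} gives $F$ and $g$ such that $u$ has correlation $1/Q^+$ with
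\[
\sum_{l\in\Z}\varphi(n/p+l)\,F(g(n+pl)\Gamma).
\]
By (F2), write $g(p\,\cdot)=A\gamma$ with $\|A\|\le Q^+$ and $\gamma(\Z)\subseteq\Gamma$. Apply \eqref{eq:lift} with $\alpha=1/p$, $\beta=0$ and $P(m,l)=g(m+pl)\gamma(l)^{-1}$. Then $z(m)=(\gamma(\cdot+m/p)\gamma^{-1},m/p)$. This is a one-parameter subgroup with $z(p)\in\tilde\Gamma$, so it is $p$-periodic.
\end{proof}

From now on, $x\in\{0,\dots,p-1\}$ and $q\in\{1,\dots,p-1\}$ are independent and uniformly random.

\begin{lemma}[Structured model]\label{lem:model}
Let $X$ be a nilmanifold of degree at most $s$ and size at most $Q$. Let $\eta\ge1/Q$, let $p\ge L_0\succ Q$ with $p$ prime, and let $f:\Z_p\to\C$ be $1$-bounded. There is a function $h=\sum_{j\in J}c_j\chi_j$, independent of $x$ and $q$, with the following properties.
\begin{enumerate}[(a)]
\item We have $|J|\le Q^+$ and $|c_j|\le1$. Each $\chi_j$ is a nilsequence of degree $O(1)$, of size and Lipschitz norm $Q^+$, whose polynomial sequence is $p$-periodic.
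\item With probability at least $0.99$, we have $|\Exp_{m<L}(f-h)(x+qm)\overline{\chi(m)}|\le\eta$ simultaneously for all multiples $L$ of $L_0$ and all $1$-bounded nilsequences $\chi$ on $X$ of Lipschitz norm at most $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=300/\eta$ and $k=2^{s+1}-1$, and let $\delta=1/Q^+$ be chosen below. Define $\ell:\C\to\R$ by $\ell(a)=|a|^2/2$ for $|a|\le B$ and $\ell(a)=B|a|-B^2/2$ otherwise. Its gradient is the projection onto the disc of radius $B$, which is $1$-Lipschitz.

Start with $h=0$ and put $u=\nabla\ell(f-h)$. While $\|u/B\|_{U^k(\Z_p)}\ge\delta$, Lemma~\ref{lem:periodic} gives $\chi_j$ with $\re\Exp u\overline{\chi_j}\ge c=1/Q^+$. Adding $c\chi_j$ to $h$ lowers $\Exp\ell(f-h)$ by at least $c^2/2$. This quantity starts at most $1/2$, so the process stops within $c^{-2}$ steps. At that point
\begin{equation}\label{eq:boost}
\|u/B\|_{U^k(\Z_p)}<\delta,\qquad \Exp|f-h-u|\le\Exp\ell(f-h)/B\le1/(2B).
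\end{equation}

Let $\psi(x,q)$ be the supremum over $\chi$ of the quantity in (b) for $L=L_0$. All but an $O(1/L_0)$ fraction of the $(s+1)$-dimensional cubes in $[L_0]$ have distinct vertices. Applying the generalized von Neumann inequality to each such cube gives
\[
\Exp_{x,q}\big\|u(x+q\,\cdot)/B\big\|_{U^{s+1}[L_0]}^{2^{s+1}}=O(\delta+1/L_0).
\]
By Lemma~\ref{lem:converse} and Markov's inequality, we can choose $\delta$ so that, with probability at least $1-B^{-2}$, the function $u(x+q\,\cdot)/B$ has correlation at most $B^{-2}$ with every $\chi$. Together with \eqref{eq:boost}, this gives $\Exp\psi\le3/B=\eta/100$.

The class of nilsequences in (b) is invariant under shifts. Hence the quantity in (b) is at most $\Exp_{i<L/L_0}\psi(x+iL_0q,q)$, and the maximal ergodic inequality finishes the proof.
\end{proof}

\subsection{Approximate and exact membership in flats}

In this subsection, $E/\Gamma$ has size at most $Q$ and $L\succ Q$.

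\begin{lemma}[Nearby flats intersect]\label{lem:flats}
\leavevmode
\begin{enumerate}[(a)]
\item Let $Z_1,Z_2$ be $Q$-flats with groups $\bH_1,\bH_2$. Suppose $z_i\in Z_i$ and $z_1=uz_2$ with $\|u\|_L\le Q$. Then $u=u_1u_2$ with $u_i\in\bH_i$ and $\|u_i\|_L\le Q^+$. In particular, if $\bH_2\subseteq\bH_1$ then $u\in\bH_1$.
\item If $z$ is $Q$-near each of $\log^{O(1)}Q$ many $Q$-flats at scale $L$, then at that scale it is $Q^+$-near a $Q^+$-flat contained in all of them.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct polynomial maps $\Pi_i:\bE\to\bH_i$ such that $\Pi_1(v)\Pi_2(v)=v$ for all $v\in\bH_1\bH_2$. They will have degree $O(1)$, and coefficients of magnitude and common denominator at most $Q^+$.

Suppose we have such maps $v_1,v_2$ for which $y=v_1^{-1}vv_2^{-1}\in\bE_{(j)}$ whenever $v\in\bH_1\bH_2$. For $j=1$, take $v_1=v_2=1$. Note that if $Y_1+Y_2\in\log\bE_{(j)}$, then $[Y_1,Y_2]=[Y_1,Y_1+Y_2]\in\log\bE_{(j+1)}$, and so
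\begin{equation}\label{eq:layer}
\exp Y_1\exp Y_2\equiv\exp(Y_1+Y_2)\pmod{\bE_{(j+1)}}.
\end{equation}
Since $y\in\bH_1\bH_2\cap\bE_{(j)}$, it follows that $\log y\in\log\bH_1+\log\bH_2+\log\bE_{(j+1)}$. By (F2), choose $Y_i\in\log\bH_i$, depending linearly on $\log y$, with $Y_1+Y_2\equiv\log y$. By \eqref{eq:layer}, the maps $v_1\exp Y_1$ and $(\exp Y_2)v_2$ work for $j+1$. After $O(1)$ rounds we obtain $\Pi_1,\Pi_2$.

(a) By (F2), write $z_i=h_i\gamma_i$, where $h_i\in\bH_i$, $\|h_i\|\le Q^+$, and $\gamma_i\in Z_i$ is $Q^+$-rational. The element $\gamma=\gamma_1\gamma_2^{-1}=h_1^{-1}uh_2$ is $Q^+$-rational and within $Q^+/L$ of $h_1^{-1}h_2\in\bH_1\bH_2$. The vector $\log(\Pi_1(\gamma)\Pi_2(\gamma))-\log\gamma$ therefore has norm at most $Q^+/L$ and denominator at most $Q^+$, so it is zero. Thus $\gamma\in\bH_1\bH_2$, and hence $u\in\bH_1\bH_2$. Since the groups are graded, we may take $u_i=D_L\Pi_i(D_L^{-1}u)$.

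(b) We begin with a remark on the case $z_1=z_2$ of the argument above. The element $\gamma^*=\Pi_1(\gamma)^{-1}\gamma_1=\Pi_2(\gamma)\gamma_2$ is $Q^+$-rational, and $z_1\in(\bH_1\cap\bH_2)\gamma^*$.

Now let $Z_1,\dots,Z_t$ be the given flats, and let $\Delta$ be the diagonal subgroup of $\bE^t$. Apply (a) to the flat $\Delta\bGam^t$, which contains $(z,\dots,z)$, and the flat $\prod_iZ_i$. We obtain $z'=uz\in\bigcap_iZ_i$ with $\|u\|_L\le Q^+$. By the remark, applied to $(z',\dots,z')$, the set $(\bigcap_i\bH_i)z'\bGam$ is a $Q^+$-flat. It lies in every $Z_i$.
\end{proof}

\begin{lemma}[Random dilates have no near misses]\label{lem:dilate}
Let $p\succ Q$ be prime, let $w\in\bE$ be $p$-periodic, and put $w^{[q]}(t)=w(qt)$. For every $Q$-flat $Z$, the probability that $w^{[q]}$ is $Q$-near $Z$ at scale $L$ but does not lie in $Z$ is at most $Q^+/L$.
\end{lemma}

\begin{proof}
Write $Z=\bH\gamma_0\bGam$ and $\bH_i=\bH\bE_{(i)}$. These graded groups descend from $\bE$ to $\bH$ in $O(1)$ steps, with abelian quotients. Take the last group $\bH_i$ in this chain with $w\in\bH_i\bGam$. We may assume $w\in\bH_i$.

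Suppose $w^{[q]}=uh\gamma$ with $\|u\|_L\le Q$, $h\in\bH$ and $\gamma\in\gamma_0\bGam$. Lemma~\ref{lem:flats}(a) gives $u\in\bH_i$, and hence $\gamma\in\bH_i$. If $\bH_i=\bH$, then $w^{[q]}\in Z$ and we are done.

Otherwise, choose a basis of the homomorphisms $\theta:\bH_i/\bH_{i+1}\to\R$ in which each $\theta$ has height $Q^+$ and depends on a single coefficient $X_e$. Scale them to take integer values on $\bH_i\cap(\bGam\cup\gamma_0\bGam)$. The displayed factorization of $w^{[q]}$ then implies
\begin{equation}\label{eq:near}
\|q^e\theta(w)\|_{\R/\Z}\le Q^+/L .
\end{equation}
For any integer $c$, the coset $w^{[c]}\bGam$ depends only on $c$ modulo $p$. Hence so does $c^e\theta(w)$ modulo $1$. As $\gcd(p^e,(p+1)^e-1)=p$, we get $\theta(w)\in p^{-1}\Z$.

If some $\theta(w)$ is not an integer, then \eqref{eq:near} has probability at most $Q^+/L$. Indeed, it confines $q^e$ to at most $pQ^+/L$ nonzero residues, and each residue has at most $e$ roots.

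It remains to exclude the case that every $\theta(w)$ is an integer. Let $(Y_\theta)$ be dual vectors of height $Q^+$ in $\log\bH_i$. By (F1), if $c$ is divisible by a suitable integer $r\le Q^+$, then $\lambda=\exp(\sum_\theta\theta(w^{[c]})Y_\theta)$ lies in $\bGam$. Since $p>r$, we may also require $c\equiv1\pmod p$. Then $w^{[c]}\lambda^{-1}\in\bH_{i+1}$ and $w^{[c]}\bGam=w\bGam$, contrary to the choice of $i$.
\end{proof}

\subsection{Flats determine averages}

\begin{definition}
Let $z,u\in\bE$ and $z'=uz$. The pairs $(z,L)$ and $(z',L')$ are \emph{$Q'$-matched} if the following holds for every graded $Q'$-rational subgroup $\bH$, every $h\in\bH$ and every $Q'$-rational $\gamma$. If $z=\sigma h\gamma$ with $\|\sigma\|_L\le Q'$, or $z'=\sigma h\gamma$ with $\|\sigma\|_{L'}\le Q'$, then $\sigma\in\bH$ and $u\in\bH$.
\end{definition}

\begin{lemma}[Comparison of averages]\label{lem:count}
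Let $E/\Gamma$ have size at most $Q$, and let $\|\Phi\|_\Lip\le Q$. Suppose $Q\prec Q'\le\min(L,L')$, and that $(z,L)$ and $(z',L')$ are $Q'$-matched. Then, for every residue class $W$ of modulus $r\le Q$,
\[
\Big|\Exp_{m<L,\ m\in W}\Phi(z(m)\Gamma)-\Exp_{m<L',\ m\in W}\Phi(z'(m)\Gamma)\Big|\le1/Q .
\]
\end{lemma}

\begin{proof}
We induct on the nilpotency class $c$ of $E$; the case $c=0$ is trivial. As $c=O(1)$, the constant in the hypothesis $Q\prec Q'$ may grow with $c$. By (F4), it suffices to obtain a prescribed accuracy $\delta=1/Q^+$ when $\Phi$ has Lipschitz norm $Q^+$ and a frequency $\xi$ of height $Q^+$. There is nothing to prove if both averages have modulus at most $\delta/2$. By symmetry, assume the first one is larger.

\emph{Factorization.} Apply Theorem~\ref{thm:leng} to $n\mapsto z(b+rn)$, where $W=b+r\Z$ and $-r\le b<0$. Let $\Theta=(\theta_i)$ be the resulting characters, and let $H=\ker\Theta$. This is a $Q^+$-rational subgroup, and $\xi$ vanishes on $H_{(c)}$.

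Write $z(t)=\exp(\sum_et^eX_e)$. Substituting $n=(t-b)/r$ in the smoothness bounds shows that $\Theta(X_e)=\beta_e+\rho_e$, where $\|\beta_e\|_\infty\le Q^+L^{-e}$ and the $\rho_e$ have a common denominator at most $Q^+$. The vector $\rho_e$ is within $Q^+/L$ of the $Q^+$-rational subspace $\Theta(\mathfrak e_e)$, so it lies in that subspace. By (F2), lift $\beta_e$ and $\rho_e$ to $B_e,C_e\in\mathfrak e_e$. Put $\sigma=\exp(\sum t^eB_e)$ and $\gamma=\exp(\sum t^eC_e)$.

Then $\|\sigma\|_L\le Q^+$, the sequence $\gamma$ is $Q^+$-rational, and $\sigma^{-1}z\gamma^{-1}$ lies in the graded group $\bH$ of $H$-valued sequences. Matching gives $\sigma,u\in\bH$. Hence $z=z_1\gamma$ and $z'=uz_1\gamma$ for some $z_1\in\bH$.

\emph{Passing to lower class.} By (F1), the sequence $\gamma(m)\Gamma$ has a period $r'\le Q^+$. Split $W$ into classes modulo $rr'$. Their relative frequencies in $[0,L)$ and in $[0,L')$ agree up to $Q^+/Q'$. On each class we have $\gamma(m)\Gamma=a\Gamma$ for a fixed $Q^+$-rational $a$ with $\|a\|\le Q^+$.

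The function $y\mapsto\Phi(ya\Gamma)$ on $H$ is invariant under $H_{(c)}$. By (F3), it descends to a function of Lipschitz norm $Q^+$ on a nilmanifold of size $Q^+$, whose group $H/H_{(c)}$ has class less than $c$.

To apply the inductive hypothesis, it remains to check that the images of $z_1$ and $uz_1$ are $Q''$-matched, where $Q\prec Q''\prec Q'$. Suppose one of the images equals $\bar\sigma\bar h\bar\gamma$ as in the definition, with $\bar h\in\bar\bH_2$. By (F2), lift $\bar\sigma$ and $\bar\gamma$ to $\sigma_2,\gamma_2\in\bH$ with bounds $(Q'')^+$. Let $\bH_2\subseteq\bH$ be the preimage of $\bar\bH_2$. Then $z$ or $z'$ equals $\sigma_2h_2(\gamma_2\gamma)$ with $h_2\in\bH_2$. Hence $\sigma_2,u\in\bH_2$, as required.
\end{proof}

\section{Proof of the algorithmic inverse theorems}

\subsection{The Goldreich-Levin theorem for nilsequences}

We now prove Theorem~\ref{thm:main}. Let $\OPT$ be the supremum in its statement, and let $\eta=\varepsilon/(Cd)$ for a large constant $C$.

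Let $X=\tilde G/\tilde\Gamma$ be the lift of $G/\Gamma$. Let $\bG$ be the group of polynomial sequences $z$ in $\tilde G$ with $z(0)=1$, in the coordinates inherited from $G$. Put $\kappa=\dim\bG=O(d)$. Let $\bG'\subseteq\bG$ consist of the sequences whose second coordinate is zero. Fix a cutoff $\varphi$ that equals $1$ on $[0,1/2]$ and is supported in $[-1/5,7/10]$. Choose powers of two
\[
2^{\Lambda}\prec Q_1\prec Q_2\prec Q_3\prec Q\prec S,\qquad R=S^{2\kappa+2},
\]
all of them at most $\exp(\Lambda^{O(1)})$, and put $L_t=SR^t$.

If $N\le S$, exhaustive search suffices. By (F2), we only need to try sequences with $\|g\|\le Q_1$ on a grid of mesh $1/(QN^s)$, estimating their correlations by sampling. So assume $N>S$.

\paragraph{The algorithm.}
\begin{enumerate}
\item Find a prime $p\in[2N,4N]$ and extend $f$ by zero to $\Z_p$. Sample $x$ and $q$, and put $\alpha=q/p$ and $\beta=x/p$. For $A\in\poly_0$ and $z\in\bG$, define
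\[
\val_L(z)=\re\Exp_{m<L}f(x+qm)\overline{\Phi_{A,\beta}(z(m)\tilde\Gamma)},\qquad \score_t(z)=\min_{L_t\le L\le L_{t+1}}\val_L(z).
\]
Here and below, scales $L$ are powers of two. All scores are estimated to within $\eta$ by sampling.
\item Search over two-variable sequences $P$ with $\|P\|\le Q_1$, on a grid of mesh $1/(QL_1^s)$. Each gives a pair $(A,z)$ by \eqref{eq:PZ}. Let $(A,z_0)$ be the pair with the best estimated $\score_0$. Fix this $A$ from now on.
\item Let $T$ be least with $L_T\ge p^2/\eta$. For $t=1,\dots,T$, set $z_t=u_tz_{t-1}$, where $u_t\in\bG'$ maximizes the estimate of
\begin{equation}\label{eq:objective}
\score_t(uz_{t-1})-\eta\|u\|_{L_{t-1}} .
\end{equation}
The search is over $u$ with $\|u\|_{L_{t-1}}\le2/\eta$ such that $D_{L_{t-1}}^{-1}u$ lies on a grid of mesh $1/(QR^{2s})$.
\item Let $P$ correspond to $(A,z_T)$ under \eqref{eq:PZ}. Let $m_0,\bar q\in[0,p)$ satisfy $x+qm_0\equiv0$ and $q\bar q\equiv1$ modulo $p$. Sample $0\le i<\lfloor L_T/p\rfloor$, put $m_i(n)=m_0+pi+\bar qn$, and return
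\[
g_i(n)=P\big(m_i(n),\ (n-x-qm_i(n))/p\big).
\]
\end{enumerate}

Both arguments of $P$ in Step 4 are affine in $n$ with integer coefficients, so $g_i$ is a polynomial sequence in $G$. Scores lie in $[-1,1]$, so elements with $\|u\|_{L_{t-1}}>2/\eta$ do worse in \eqref{eq:objective} than $u=1$. By \eqref{eq:small}, $u_t$ therefore maximizes \eqref{eq:objective} over \emph{all} of $\bG'$, up to an error $O(\eta)$. We write $v_t=\score_t(z_t)$.

\paragraph{The initial score.} Let $g^*$ have correlation at least $\OPT-\eta$, and take $P(m,k)=g^*(x+qm+pk)$. By \eqref{eq:lift}, the corresponding $\val_L$ equals $\Exp_{m<L}a(x+qm)$ for a fixed function $a:\Z_p\to[-1,1]$ of mean at least $(N/p)\OPT-\eta$.

This average has variance at most $1/L$. Indeed, values of $m$ that are distinct modulo $p$ give a uniformly random pair of distinct points, and complete periods contribute no variance. By Chebyshev's inequality, summed over $L\ge L_0$, all these averages are within $\eta$ of the mean with probability at least $0.99$.

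By (F2), we may assume $\|P\|\le Q_1$ without changing \eqref{eq:lift}. Rounding to the grid changes it by at most $\eta$ for $m<L_1$. Hence
\begin{equation}\label{eq:initial}
v_0\ge(N/p)\OPT-O(\eta).
\end{equation}

\paragraph{Relations.} The size of $X$ and the Lipschitz norm of $\Phi_{A,\beta}$ are at most $Q_2$. Apply Lemma~\ref{lem:model} with parameter $Q_2$, so that its bounds are at most $Q_3$, and assume that the event in part (b) holds.

Write $\chi_j(n)=F_j(g^{(j)}(n)\Gamma_j)$. By (F2), write $g^{(j)}(x)=a_j\gamma_j$ with $\|a_j\|\le Q_3^+$ and $\gamma_j\in\Gamma_j$. Put $w_j(t)=a_j^{-1}g^{(j)}(x+qt)\gamma_j^{-1}$. Then $w_j(0)=1$ and
\begin{equation}\label{eq:model}
h(x+qm)=\sum_{j\in J}c_jF_j(a_jw_j(m)\Gamma_j).
\end{equation}
We add one more sequence, $w_0(t)=qt/p$ on $\R/\Z$. Let $\bG_j$ be the group of sequences to which $w_j$ belongs.

For fixed $x$, any tuple of the $w_j$ is the dilate by $q$ of a fixed $p$-periodic sequence. Fix $Q_4$ with $Q\prec Q_4\prec S$. By Lemma~\ref{lem:dilate} and a union bound, the following holds with probability at least $0.99$, and we assume it.
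\begin{quote}
$(*)$\quad If a tuple of at most $\kappa+1$ of the $w_j$, with repetitions allowed, is $Q_4$-near a $Q_4$-flat at a scale $L\ge L_0$, then it lies in that flat.
\end{quote}

A \emph{relation} is a pair $\rho=(j,Z)$, where $j\in J\cup\{0\}$ and $Z$ is a $Q$-flat in $\bG\times\bG_j$. There are at most $Q^+$ relations. A sequence $z\in\bG$ \emph{satisfies} $\rho$ if $(z,w_j)\in Z$. Let $\cR_L(z)$ be the set of relations for which $(z,w_j)$ is $Q$-near $Z$ at scale $L$. This set shrinks as $L$ grows.

If $Z$ has group $\bH$, put $\bK_\rho=\{u\in\bG:(u,1)\in\bH\}$. For a set $\cS$ of relations, put $\bK(\cS)=\bigcap_{\rho\in\cS}\bK_\rho$. Left multiplication by $\bK(\cS)$ preserves every relation in $\cS$. These groups are connected, so at most $\kappa$ members of $\cS$ already cut out $\bK(\cS)$. In particular, $\bK(\cS)$ is graded and $Q^+$-rational.

Every $z_t$ satisfies the relation $\rho_0$ which says that its second coordinate equals $w_0$ modulo $1$. We have $\bK_{\rho_0}=\bG'$.

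\begin{claim}[Making relations exact]\label{cl:exact}
Let $L\ge L_0$ and $z\in\bG$.
\begin{enumerate}[(a)]
\item If $y$ and $uy$ both satisfy $\rho$ and $\|u\|_L\le Q^+$, then $u\in\bK_\rho$.
\item There is $y=uz$ with $\|u\|_L\le Q^+$ that satisfies every relation in $\cR_L(z)$.
\item If $L'\ge L$ and $\bK(\cR_{L'}(z))=\bK(\cR_L(z))$, then the sequence given by (b) at scale $L'$ satisfies every relation in $\cR_L(z)$.
\end{enumerate}
\end{claim}

\begin{proof}
Part (a) is Lemma~\ref{lem:flats}(a).

For (b), first consider at most $\kappa+1$ relations from $\cR_L(z)$, and let $w$ be the corresponding tuple of sequences $w_j$. By Lemma~\ref{lem:flats}(b), the point $(z,w)$ is $Q^+$-near a point $(z',w')$ of a $Q^+$-flat $Z$ that lies in the preimages of all the given flats. Let $\bH$ be the group of $Z$, and let $\pi$ be the projection onto the $w$-coordinates.

The flat $\pi(Z)$ is $Q^+$-near $w$, so it contains $w$ by $(*)$. By Lemma~\ref{lem:flats}(a), we have $w=u'w'$ with $u'\in\pi(\bH)$ and $\|u'\|_L\le Q^+$. By (F2), applied in each degree, $u'$ lifts to an element of $\bH$ of norm $Q^+$ at scale $L$. This element moves $(z',w')$ to a point $(y,w)\in Z$. So $y$ satisfies the chosen relations.

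Now choose $\cS_0\subseteq\cR_L(z)$ with $|\cS_0|\le\kappa$ and $\bK(\cS_0)=\bK(\cR_L(z))$. Let $y$ be the sequence just constructed for $\cS_0$. For $\rho\in\cR_L(z)$, let $y_\rho$ be the one constructed for $\cS_0\cup\{\rho\}$. By (a), $y\in\bK(\cS_0)y_\rho\subseteq\bK_\rho y_\rho$. Hence $y$ satisfies $\rho$.

For (c), let $y$ and $y'$ be given by (b) at scales $L$ and $L'$. Both satisfy $\cR_{L'}(z)$, so (a) gives $y'\in\bK(\cR_{L'}(z))y=\bK(\cR_L(z))y$.
\end{proof}

The next claim says that a good candidate lies next to a coset that stays good at all later scales.

\begin{claim}[Persistence]\label{cl:persist}
For every $t$, there are a set $\cS\ni\rho_0$ of relations and a sequence $y=uz_t$ satisfying them, with $\|u\|_{L_t}\le Q^+/S$, such that the following holds. For every $y_1\in\bK(\cS)y$ and every $t'>t$, there is $u'\in\bK(\cS)$ with
\[
\|u'\|_{L_{t'-1}}\le Q^+/S\qquad\text{and}\qquad\score_{t'}(u'y_1)\ge v_t-4\eta .
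\]
\end{claim}

\begin{proof}
\emph{Choice of $\cS$ and $y$.} Put $\ell_i=L_tS^i$ for $0\le i\le2\kappa+2$. The groups $\bK(\cR_{\ell_i}(z_t))$ increase with $i$, so the groups at $i$ and $i+2$ coincide for some $i$. Let $\cS=\cR_{\ell_i}(z_t)$ and $\bK=\bK(\cS)$. By Claim~\ref{cl:exact}(c), some $y=uz_t$ with $\|u\|_{\ell_{i+2}}\le Q^+$ satisfies $\cS$.

Write $\ell=\ell_{i+1}$. Then $\|u\|_\ell\le Q^+/S$, so $\val_\ell(y)\ge v_t-\eta$ by \eqref{eq:small}. If $(j,Z)\in\cR_\ell(y)$, then $(z_t,w_j)$ is $Q^+$-near $Z$ at scale $\ell$, and hence $Q$-near $Z$ at scale $\ell_i$. Therefore $\cR_\ell(y)=\cS$.

\emph{Choice of $u'$.} Let $\nu\le Q^+$ be the number of relations. Take an integer combination $Y$ of an integer basis of $\log\bK$, with random coefficients in $[2\nu]$. With positive probability, $Y\notin\log\bK_\rho$ for every $\rho$ with $\bK\not\subseteq\bK_\rho$. Fix such a $Y$. It has norm at most $Q^+$ and distance at least $1/Q^+$ from each of these subspaces. For $0\le b\le\nu$, put
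\[
u^{(b)}=D_{L_{t'-1}}\exp(bY/S)\in\bK .
\]
We show that each $\rho\notin\cS$ belongs to $\cR_{L_{t'}}(u^{(b)}y_1)$ for at most one $b$.

Suppose first that $\bK\subseteq\bK_\rho$, and that $\rho$ belongs to one of these sets. Claim~\ref{cl:exact}(b) gives a sequence near $u^{(b)}y_1$ satisfying $\cS\cup\{\rho\}$. By Claim~\ref{cl:exact}(a), it lies in $\bK y$. Then $y$ satisfies $\rho$, contradicting $\cR_\ell(y)=\cS$.

Suppose next that $\bK\not\subseteq\bK_\rho$, and that $\rho$ belongs to the sets for both $b$ and $b'$. Claim~\ref{cl:exact}(b) gives $\sigma,\sigma'$, of norm at most $Q^+/R$ at scale $L_{t'-1}$, such that $\sigma u^{(b)}y_1$ and $\sigma'u^{(b')}y_1$ satisfy $\rho$. By Claim~\ref{cl:exact}(a), we have $\sigma u^{(b)}(\sigma'u^{(b')})^{-1}\in\bK_\rho$. After rescaling, $(b-b')Y/S$ is within $Q^+/R$ of $\log\bK_\rho$. Since $R\ge S^4$, this forces $b=b'$.

Hence there is $u'=u^{(b)}$ such that $\cR_L(u'y_1)=\cS$ for all $L\ge L_{t'}$.

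\emph{The score.} Fix $L\ge L_{t'}$ and $j\in J$. We check that the pairs $((y,w_j),\ell)$ and $((u'y_1,w_j),L)$ are $Q$-matched. A factorization $\sigma h\gamma$ of either sequence, with $h\in\bH$, gives a relation $(j,\bH\gamma\bGam)$ in $\cS$. Both sequences then lie in this flat, so $\sigma\in\bH$ by Lemma~\ref{lem:flats}(a). Their quotient lies in $\bK\times\{1\}\subseteq\bH$, as required.

Apply Lemma~\ref{lem:count}, with parameter $Q_3^+$, to the product of $\overline{\Phi_{A,\beta}}$ with each term of \eqref{eq:model}. The two correlations with $h(x+q\,\cdot)$ differ by at most $\eta$. By Lemma~\ref{lem:model}(b), we get $\val_L(u'y_1)\ge\val_\ell(y)-3\eta\ge v_t-4\eta$.
\end{proof}

\begin{claim}[The losses do not accumulate]\label{cl:loss}
$v_T\ge v_0-O(\kappa\eta)$.
\end{claim}

\begin{proof}
Write $z_T=U_tz_t$, so that $U_t=U_{t+1}u_{t+1}$. Backward induction using \eqref{eq:small} gives $\|U_t\|_{L_t}\le3/\eta$. Consider the groups
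\[
\bK_t=\bK(\cR_{L_t}(z_T)),
\]
which are defined using the \emph{final} sequence. They increase with $t$, so $\{0,\dots,T\}$ splits into at most $\kappa+1$ intervals on which $\bK_t$ is constant. It therefore suffices to prove $v_{t'}\ge v_t-O(\eta)$ in two cases: when $t'=t+1$, and when $t'>t$ and $\bK_{t'}=\bK_t$.

Let $\cS$ and $y=uz_t$ be given by Claim~\ref{cl:persist}. Every sequence considered below satisfies $\rho_0$, so all the corrections lie in $\bG'$ by Claim~\ref{cl:exact}(a).

If $t'=t+1$, take $y_1=y$. The correction $u'u$ has norm at most $1$ at scale $L_t$ and achieves score at least $v_t-4\eta$. Since $u_{t+1}$ nearly maximizes \eqref{eq:objective}, we get $v_{t+1}\ge v_t-O(\eta)$.

Suppose now that $\bK_{t'}=\bK_t$. We have $z_T=U_tu^{-1}y$ and $\|U_tu^{-1}\|_{L_t}\le Q$, so $\cS\subseteq\cR_{L_t}(z_T)$. By Claim~\ref{cl:exact}(c), some $y_1=\sigma z_T$ with $\|\sigma\|_{L_{t'}}\le Q^+$ satisfies $\cS$. By Claim~\ref{cl:exact}(a) at scale $L_t$, we have $y_1\in\bK(\cS)y$. Take $u'$ from Claim~\ref{cl:persist}. Then
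\[
u'y_1=(u'\sigma U_{t'})\,u_{t'}\,z_{t'-1},\qquad \|u'\sigma U_{t'}\|_{L_{t'-1}}\le Q^+/S .
\]
By \eqref{eq:small}, the penalty in \eqref{eq:objective} for this correction exceeds the penalty for $u_{t'}$ by at most $\eta$. Hence $v_{t'}\ge\score_{t'}(u'y_1)-O(\eta)\ge v_t-O(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:initial} and Claim~\ref{cl:loss}, we have $\val_{L_T}(z_T)\ge(N/p)\OPT-O(d\eta)$.

The integers $m_i(n)$, for $0\le n<p$ and $0\le i<\lfloor L_T/p\rfloor$, are distinct. They form a set that differs from $[0,L_T)$ in $O(p^2)=O(\eta L_T)$ elements. Also $x+qm_i(n)\equiv n\pmod p$, and for $n\in[N]$ the value of \eqref{eq:lift} at $m_i(n)$ is $F(g_i(n)\Gamma)$. Since $f$ vanishes outside $[N]$,
\[
\Exp_i\ \re\Exp_{n\in[N]}f(n)\overline{F(g_i(n)\Gamma)}\ge\OPT-O(d\eta).
\]
Every term of this average is at most $\OPT$. By Markov's inequality, if $C$ is large enough then $g_i$ has correlation at least $\OPT-\varepsilon$ with probability at least $0.99$.

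We turn to the complexity. Each grid has $\exp(\Lambda^{O(1)})$ points, and there are $O(d\log N)$ pairs $(t,L)$. For each pair, we draw one fresh sample of $\eta^{-2}\Lambda^{O(1)}\log\log N$ values $m<L$. By Hoeffding's inequality, all estimates are accurate with probability at least $0.99$. The queried points $x+qm$ do not depend on earlier answers, and values of $f$ and $F$ are needed only to accuracy $O(\eta)$.

The prime is found in time $(\log N)^{O(1)}$ with probability at least $0.99$. By the Baker-Campbell-Hausdorff formula, the coordinates of $z_t=u_t\cdots u_1z_0$ are polynomials of degree $O(1)$ in those of the factors. So all group operations involve rationals with $\Lambda^{O(1)}\log N$ bits. This gives the stated running time. The six failure events have total probability less than $0.1$.
\end{proof}

\subsection{The inverse and decomposition theorems}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
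Let $Q$ and $F(g(n)\Gamma)$ be given by Theorem~\ref{thm:LSS}. We reduce to $Q^+$ explicit choices of $G/\Gamma$ and $F$.

There are $Q^+$ choices of structure constants and filtration dimensions. One can test in time $Q^+$ which of them describe a nilmanifold with an adapted Mal'cev basis. This amounts to checking the Lie algebra conditions, and checking that the group operations, which are polynomials of degree $O(1)$ in Mal'cev coordinates, preserve integer points.

Normalize Haar measure so that $G/\Gamma$ has volume $1$. Let $\omega\ge0$ be a product of tent functions in exponential coordinates, of width $1/Q^+$ and integral $1$. Put $K_b(y\Gamma)=\sum_{\gamma\in\Gamma}\omega(y\gamma b^{-1})$. Then
\[
\int_{G/\Gamma}K_b(y\Gamma)F(b\Gamma)\,db=\int_G\omega(a)F(a^{-1}y\Gamma)\,da ,
\]
which is within $1/(2Q)$ of $F(y\Gamma)$. Hence $K_b(g(n)\Gamma)$ has correlation at least $1/(2Q)$ with $f$ for some $b$ with $\|b\|\le Q^+$.

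The function $K_b(y\Gamma)$ is $Q^+$-Lipschitz in both variables, and can be evaluated on a fundamental domain in time $Q^+$. We may therefore round $b$ to a grid of mesh $1/Q^+$, rescale $K_b$ to be $1$-bounded, and multiply by a power of $i$. This leaves $Q^+$ explicit functions, one of which has $\OPT\ge1/Q^+$.

Run Theorem~\ref{thm:main} on all these choices, with $\varepsilon$ equal to half of this bound. Estimate the correlations of the outputs by sampling, and return the best one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Run the iteration from the proof of Lemma~\ref{lem:model} on $[N]$, with $B=1/\varepsilon$. In each round, apply Theorem~\ref{thm:inverse} to $u/B$ with $\delta=\varepsilon^2$, and let $c$ be the correlation that it guarantees. Estimate the correlation of the output to within $c/4$. Stop if the estimate has modulus less than $3c/4$. Otherwise the true correlation is at least $c/2$, and adding a suitable multiple of the output to $h$ lowers $\Exp\ell(f-h)$ by $\Omega(c^2)$.

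There are $O(c^{-2})$ rounds. By repetition, we may assume that all calls and estimates succeed. At the end, take $f_1=u$ and $f_2=f-h-u$. Then $\|f_1\|_{U^{s+1}[N]}\le B\delta=\varepsilon$, and $\Exp|f_2|\le\varepsilon$ as in \eqref{eq:boost}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

A counting argument shows that logarithmically many queries are necessary.

\begin{theorem}
Fix $\eta>0$. Suppose an algorithm makes at most $t$ queries to $f:[N]\to\{-1,1\}$. Suppose that, whenever $f$ has correlation at least $1/2$ with a linear phase, it returns with probability at least $2/3$ a $1$-bounded function $\chi$ with $|\Exp f\overline\chi|\ge\eta$. Then $t\ge\frac12\log_2N-O_\eta(1)$.
\end{theorem}

By Lemma~\ref{lem:converse}, such functions have $U^{s+1}[N]$-norm $\Omega(1)$. The bound therefore applies to the tasks of Theorems~\ref{thm:main} and~\ref{thm:inverse} for small constant $\varepsilon$ and $\delta$.

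\begin{proof}
We may assume $N$ is large. For $a$ coprime to $N$, let $f_a(n)$ be the sign of $\cos(2\pi an/N)$, with the sign of $0$ taken to be $1$. Its correlation with $e(an/N)$ is $2/\pi-o(1)$.

Approximate the square wave by its Fej\'er means. For some $D=D(\eta)$, the function $f_a$ is within $\eta/2$ in $L^1$ of a sum $\sum_{0<|j|\le D}c_je(jan/N)$ with $|c_j|\le1$. So if $\chi$ is a valid output for $f_a$, then $|\widehat\chi(ja)|\ge\eta/(4D)$ for some $0<|j|\le D$.

By Parseval's identity, $\chi$ has $O_\eta(1)$ Fourier coefficients this large. Each congruence $ja\equiv\xi\pmod N$ has at most $D$ solutions $a$. Hence one output is valid for only $O_\eta(1)$ values of $a$.

Fix the random choices of the algorithm so that it succeeds for at least two thirds of the $a$ coprime to $N$. There are $\Omega(\sqrt N)$ such $a$, and the algorithm now has at most $2^t$ possible outputs. Thus $2^t=\Omega_\eta(\sqrt N)$.
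\end{proof}

\end{document}
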